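\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\setlist{nosep}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\fs}{\mathfrak s}
\newcommand{\Mbar}{\overline M}
\newcommand{\nar}{\mathrm{nar}}
\newcommand{\bro}{\mathrm{bro}}
\newcommand{\st}{\mathrm{st}}
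\newcommand{\MF}{\operatorname{MF}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tot}{\operatorname{tot}}

\title{Gamma conjectures and Stokes data\\for Landau--Ginzburg models of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $W$ be a quasi-homogeneous isolated singularity whose charges have sum
less than one, and let $G$ be an admissible group of diagonal symmetries.
We determine the small quantum connection of $(W,G)$, its spectrum and its
Stokes decomposition, in the algebraic FJRW theory of Polishchuk and
Vaintrob. We assume neither that $W$ is invertible, nor that its weights
divide its degree, nor that the theory is concave. This proves the mirror
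conjecture, the quantum spectrum conjecture and the weak and strong Gamma
conjectures of Shen and Zhang in that theory. At every admissible phase,
the Gamma framing carries a mutation of Orlov's semiorthogonal
decomposition to the Stokes decomposition. The proof combines a
wall-crossing formula that allows broad insertions with Mellin--Barnes
asymptotics on sectors wider than $\pi$. The weak Gamma conjecture also
follows, for every $W$, in the analytic theory of Fan, Jarvis and Ruan.
\end{abstract}
\noindent\textbf{Keywords.} FJRW theory; Gamma conjecture; Quantum spectrum;
Matrix factorization; Wall-crossing; Stokes decomposition.

\section{Introduction and main results}
Let $W\in\C[x_1,\ldots,x_N]$ be quasi-homogeneous of degree $d$, with
coprime weights $w_j$, charges $q_j=w_j/d\in(0,\frac12]$ and an isolated
critical point. Let $G$ be a finite group of diagonal symmetries of $W$
containing $J=e^{2\pi iq}$, where $q=(q_1,\ldots,q_N)$. We assume that the
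pair is \emph{of general type}:
\[
 \nu=d-\sum_jw_j>0 .
\]
Put $\kappa=\nu/d$. By a theorem of Orlov, the graded matrix factorizations
of $W$ consist of the derived category of the hypersurface $W=0$ together
with $\nu|G|/d$ exceptional objects. The question is whether the quantum
connection of $(W,G)$ recovers this decomposition.

Shen and Zhang \cite{SZ} made the question precise for $G=\langle J\rangle$,
in analogy with Conjecture $\OO$ and the Gamma conjectures for Fano
manifolds \cite{GGI}. They conjectured a mirror formula, a description of
the dominant eigenvalues of quantum multiplication, and an identification
of the fastest decaying flat sections with the exceptional objects
\cite[Conjectures 1.9, 1.4 and 1.12]{SZ}. Their results cover Fermat
polynomials, in part, and the mirror simple singularities. A general $W$
presents two obstacles: its virtual class is not an Euler class, and its
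broad sectors interact with the narrow ones. We treat all $W$ and $G$.

\subsection{The main result}
Write $g=e^{2\pi i\theta(g)}\in G$ with $\theta(g)\in[0,1)^N$. Let $V_g$ be
the fixed subspace of $g$ and $W_g=W|_{V_g}$. The state space is
\[
 H=\bigoplus_{g\in G}H_g,\qquad
 H_g=\bigl(\Omega^{\mathrm{top}}_{V_g}/dW_g\wedge\Omega^{\mathrm{top}-1}_{V_g}\bigr)^G .
\]
The sector $g$ is \emph{narrow} if $V_g=0$ and \emph{broad} otherwise, so
that $H=H_\nar\oplus H_\bro$. A narrow sector has a generator $e_g$, with
$(e_g,e_{g^{-1}})=1$, and $e_J$ is the unit. The grading operator $\mu$
acts on $H_g$ by $\sum_{\theta_j(g)\ne0}(\theta_j(g)-\frac12)$. Until
Section~\ref{sec:scope} says otherwise, all correlators are those of the
reduced cohomological field theory of Polishchuk and Vaintrob \cite{PV}.

Put $\Theta=\{\theta\in\Q^N:e^{2\pi i\theta}\in G\}$ and
$|\theta|=\sum_j\theta_j$. For $\theta\in\Theta$, let $e_\theta$ be the
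generator of the sector $e^{2\pi i\theta}$ if that sector is narrow, and
zero otherwise. If all $\theta_j$ are positive, define
\begin{equation}\label{I}
 c_\theta(z)=\Bigl(\prod_{j=1}^N\prod_{\substack{0<b<\theta_j\\ b-\theta_j\in\Z}}bz\Bigr)e_\theta,
 \qquad
 I_\theta(t,z)=\sum_{n\ge0}\frac{t^n}{n!\,z^n}\,c_{\theta+nq}(z).
\end{equation}
The small $I$-function of \cite{SZ} is $ztI_q$. We have
$I_q=e_J+\tau(t)/z+O(z^{-2})$ for a polynomial $\tau(t)\in tH_\nar[t]$
(Lemma~\ref{lct}). Define $X(t)=\tau'(t)\star_{\tau(t)}$ and
\[
 (S(t,z)a,b)=(a,b)+\sum_{n\ge1}\frac1{n!}
 \Bigl\langle\frac a{-z-\psi},b,\tau(t),\ldots,\tau(t)\Bigr\rangle_{0,n+2}.
\]
We will see that $X(t)$ is a polynomial. The small quantum connection is
then
\begin{equation}\label{connection}
 \nabla=z\partial_z-\frac Ez+\mu,\qquad E=\kappa X(1).
\end{equation}
The variable $z$ always lies on the universal cover of $\C^*$. Put
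\[
 T=\nu\Bigl(d^{-d}\prod_jw_j^{w_j}\Bigr)^{1/\nu},\qquad
 u_\ell=Te^{2\pi i\ell/\nu}\quad(\ell\in\Z).
\]

Let $\widetilde G\subset(\C^*)^N$ be generated by $G$ and the elements
$(\lambda^{w_1},\ldots,\lambda^{w_N})$. A character $\rho$ of
$\widetilde G$ has degree $\ell$ if it takes such an element to
$\lambda^\ell$. There are $|G|/d$ characters of each degree. Let $\cD$ be
the category of $\widetilde G$-equivariant matrix factorizations of $W$,
and let $k_\rho\in\cD$ be the stabilized residue field twisted by $\rho$.
One has $\HH_*(\cD)\cong H$ \cite[Theorem 2.6.1]{PV}. Following
\cite{CIR,SZ}, the Gamma framing is
\[
 \fs(a)=\frac{S(1,z)z^{-\mu}\widehat\Gamma a}{(2\pi)^{N/2}|G|^{1/2}},
 \qquad
 \widehat\Gamma|_{H_g}=e^{-\pi i\mu}\prod_j\Gamma(1-\theta_j(g)).
\]
For an object $\cF$ we abbreviate $\fs(\ch\cF)$ to $\fs(\cF)$.

\begin{theorem}[Mirror formula, spectrum and Gamma classes]\label{main}
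For every pair $(W,G)$ of general type the following hold.
\begin{enumerate}[label=(\roman*)]
\item The operator $S(t,z)$ preserves $H_\nar$ and is the identity on
$H_\bro$. The operator $X(t)$ is polynomial in $t$, and
$S(t,z)^{-1}e_J=I_q(t,z)$.
\item The characteristic polynomial of $E$ is
\[
 \det(\lambda-E)=\lambda^{\dim H-\nu|G|/d}\,(\lambda^\nu-T^\nu)^{|G|/d}.
\]
\item If $\rho$ has degree $\ell$, then
\[
 \fs(k_\rho)=e^{-u_\ell/z}\bigl(v_\rho+O(z)\bigr)
 \qquad\text{as }z\to0\text{ in }|\arg z-2\pi\ell/\nu|\le\pi .
\]
For fixed $\ell$, the $v_\rho$ are an orthonormal basis of
$\ker(E-u_\ell)$. The sections $\fs(k_\rho)$ span the space of flat
sections $s$ for which $e^{u_\ell/z}s$ has moderate growth on the ray
$\arg z=2\pi\ell/\nu$.
\end{enumerate}
\end{theorem}

For $G=\langle J\rangle$, the three parts give the mirror conjecture, the
quantum spectrum conjecture, and the weak and strong Gamma conjectures of
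\cite{SZ}. The weak form is the growth bound in (iii) for the single
function $(\fs(k_\rho),e_J)$. The lift of the ray matters, since another
lift changes $\ell$ by a multiple of $\nu$.

For example, $W=x_1^7+x_1x_2^4+x_1x_3^3+x_2^2x_3^2$ has weights $(2,3,4)$
and degree $14$. No invertible polynomial has these weights. With
$G=\langle J\rangle$ there are twelve narrow and five broad states,
$\tau(t)=te_{J^2}$, and $\det(\lambda-E)=\lambda^{12}(\lambda^5-T^5)$.

\subsection{Orlov's decomposition and the Stokes data}
Let $\cX=[(W^{-1}(0)\setminus0)/\widetilde G]$ and
$\Sigma=\{0\}\cup\{u_\ell:\ell\in\Z\}$. Call $\phi\in\R$ \emph{admissible}
if $h_\phi(u)=\operatorname{Im}(e^{-i\phi}u)$ is injective on $\Sigma$.
Let $\cS_u^\phi$ be the space of flat sections $s$ such that $e^{u/z}s$ has
moderate growth on some sector $|\arg z-\phi|<\pi/2+\epsilon$.

\begin{theorem}[Stokes decomposition]\label{stokes}
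For every admissible $\phi$, the space of flat sections is
$\bigoplus_{u\in\Sigma}\cS^\phi_u$. There is a semiorthogonal decomposition
$\cD=\langle\cA_u\rangle_{u\in\Sigma}$, ordered by decreasing $h_\phi$ and
obtained from Orlov's by mutations, such that
\[
 \fs\bigl(\HH_*(\cA_u)\bigr)=\cS_u^\phi\qquad(u\in\Sigma).
\]
The category $\cA_0$ is equivalent to $D^b(\cX)$. Every other $\cA_u$ is
generated by $|G|/d$ mutually orthogonal exceptional objects. For any two
of these exceptional objects, the Stokes pairing
$(\fs(\cF)(e^{-\pi i}z),\fs(\cF')(z))$ equals $\chi(\cF,\cF')$.
\end{theorem}

This is the Landau--Ginzburg counterpart of the decomposition conjectured
for Fano manifolds by Sanda and Shamoto \cite{SS}. It includes the
eigenvalue zero, and hence all broad states.

\subsection{The analytic theory}\label{sec:scope}
The conjectures in \cite{SZ} are phrased with the analytic virtual cycle
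of Fan, Jarvis and Ruan \cite{FJR}. The analytic and algebraic theories are
expected to coincide, and Chang, Li and Li proved that they do when all
insertions are narrow \cite{CLL}. Their theorem gives the following.

\begin{corollary}[Consequences for the analytic cycle]\label{analytic}
In the theory of \cite{FJR}, the weak Gamma conjecture and the narrow
component of the mirror formula hold for every pair
$(W,\langle J\rangle)$ of general type. If no nonzero vector of $H_\bro$ is
fixed by all diagonal symmetries of $W$, then the full mirror formula and
the expansion in Theorem~\ref{main}(iii) hold there too.
\end{corollary}

We do not compare the two theories in broad sectors. The remaining
assertions of Theorems~\ref{main} and \ref{stokes} are therefore proved
only for the algebraic theory.

\subsection{The strategy of proof}
We do not compute the non-concave virtual class. We replace the insertions
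$\tau(t)$ by light markings of type $J^2$, which are allowed to collide. A
stable curve with two heavy markings and some light ones is a chain, and
every spin bundle has negative degree on each of its components. The
resulting theory is concave for \emph{all} heavy insertions, and its broad
correlators vanish.

The work lies in justifying the replacement when the heavy insertions, or
the nodes created by collisions, are broad. We characterize the
Polishchuk--Vaintrob factorization by two conditions that are preserved on
passing to subcomplexes. This gives a formula for removing a rational
tail, and localization on a master space then gives the wall-crossing.

The same localization shows that the vectors $SI_\theta$ form a polynomial
frame of $H_\nar$ with determinant one. In this frame every component of
$\fs(k_\rho)$ is a Mellin--Barnes integral, so Barnes' expansion applies to
the whole vector. Finally we rotate these sections to a common phase and
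match the changes with mutations.

\subsection{Related works}
The relation between Stokes data and exceptional collections goes back to
Dubrovin \cite{Dub}. Iritani introduced the Gamma integral structure
\cite{Iri}, and Chiodo, Iritani and Ruan constructed its FJRW version and
related it to Orlov's equivalence when $\nu=0$ and all $w_j$ divide $d$
\cite{CIR}. Acosta obtained the $I$-function for Fermat weights with
$\nu\ne0$ \cite{Aco}. Gu\'er\'e proved a mirror theorem without concavity
for chain polynomials, by a formula for the virtual class that depends on
invertibility \cite{Gue}.

The closest work is \cite{SZ}. It proves the spectrum conjecture and the
Gamma conjectures for the mirror simple singularities and for
$\sum x_j^d$ with $d-N>1$, and the weak Gamma conjecture for all Fermat
polynomials. It also deduces the weak conjecture from the mirror formula
by means of Barnes' expansion, and it finds the inverse Gram matrix of the
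$k_\rho$ among the Stokes coefficients of a scalar equation.
Section~\ref{sec:asymptotics} extends that use of Barnes' expansion from
one component to all of them.

Wall-crossing with light markings is due to Ciocan-Fontanine and Kim for
quasimaps \cite{CFK}, and to Ross--Ruan \cite{RR}, Zhou \cite{Zhou} and
Clader--Janda--Ruan \cite{CJR} for narrow insertions and Fermat weights.
We use Zhou's master space of curves and his method of localization; the
class that we integrate is what is new. Lemma~\ref{ramond} extends
Polishchuk's vanishing theorem for $r$-spin curves \cite{Pol04}. The series
$I_\theta$ satisfy a GKZ system of the kind studied by Borisov and Horja
\cite{BH}.

Section~\ref{sec:class} constructs the virtual class for colliding
markings. Section~\ref{sec:wall} proves the wall-crossing and computes the
connection. Section~\ref{sec:asymptotics} establishes the asymptotics and
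completes Theorem~\ref{main}. Section~\ref{sec:stokes} proves
Theorem~\ref{stokes}.

\section{Spin curves and the virtual class}\label{sec:class}
\subsection{Spin data}
All curves are nodal of genus zero, with markings $p_i$ in the smooth
locus. Each marking has a \emph{type} $\theta^i\in\Theta$, of one of two
kinds.
\begin{itemize}
\item A \emph{positive} marking has all $\theta^i_j>0$. Positive markings
may coincide. The type $\theta(g)$ of a narrow $g$ represents the insertion
$e_g$.
\item A \emph{broad} marking has type $\theta(g_i)$ with $g_i$ broad. It is
disjoint from all other markings and carries an insertion $a_i\in H_{g_i}$.
\end{itemize}
We assume $-2q+\sum_i(q-\theta^i)\in\Z^N$; otherwise all classes below are
zero by definition.

Let $r$ be the exponent of $G$. A \emph{spin datum} on a family of marked
curves over a base $Y$ consists of the following. First, a twisted curve
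$\pi:\cC\to Y$ with the given coarse space, stabilizer $\mu_r$ at the nodes
and no other stack structure. Second, line bundles $L_1,\ldots,L_N$ on
$\cC$ with isomorphisms
\begin{equation}\label{spin}
 \bigotimes_jL_j^{M_j}\cong
 \omega_\pi^{\langle M,q\rangle}\Bigl(\sum_i\langle M,q-\theta^i\rangle p_i\Bigr)
 \qquad(M\in\Z^N,\ \langle M,\Theta\rangle\subset\Z),
\end{equation}
multiplicative in $M$. Third, at each broad marking, trivializations of the
$L_j|_{p_i}$ with $\theta_j^i=0$, compatible with \eqref{spin} and the
residue. For distinct markings with types in $[0,1)^N$, these are the
rigidified spin curves of \cite{PV}, with the stack structure at the
markings forgotten. Enlarging the stabilizers at the nodes does not affect
any pushforward used below.

The stack of spin data is proper, quasi-finite and surjective over $Y$,
as is any stack of roots on twisted curves \cite{Chi}. In genus zero the
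Picard group of a fibre of $\cC$ is torsion free. A fibre therefore has
only one spin datum, up to the action of $G$ on the trivializations. Thus
a spin datum exists after an alteration of $Y$, and any two become
isomorphic, up to that action, after a further alteration.

Put $\cV=\bigoplus L_j$ and $K=R\pi_*\cV$. Let $U=\bigoplus V_{g_i}$ and
$W_U=\sum W_{g_i}$, the sums running over the broad markings, and let $D$
be the divisor of those markings. The trivializations give
$\ev:K\to U\otimes\OO_Y$. A monomial $x^M$ of $W$ has
$\langle M,q\rangle=1$, and $\langle M,\theta^i\rangle\ge1$ unless it
involves only coordinates of $V_{g_i}$. Hence \eqref{spin} defines a
polynomial map $W:\cV\to\omega_\pi(D)$, whose residues add up to
$W_U\circ\ev$. If a section $x$ of $\cV$ on a fibre has $\ev(x)=0$, then
$dW(x)$ is a regular section of $\cV^\vee\otimes\omega$. It vanishes only
for $x=0$, because the critical point of $W$ is isolated.

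\subsection{Koszul models}
Let $Y$ be smooth and projective. A \emph{model} consists of a complex of
vector bundles $\beta:A\to B$ with an isomorphism $[A\to B]\cong K$ in the
derived category, a map $Z:A\to U\otimes\OO_Y$ representing $\ev$, and a
section $\alpha$ of $\Sym A^\vee\otimes B^\vee$, subject to two conditions.
\begin{enumerate}[label=(M\arabic*)]
\item On $\tot(A)$ one has $\langle\alpha,\beta\rangle=-W_U\circ Z$.
\item If $y\in Y$ is a closed point and $x\in\ker\beta_y\cap\ker Z_y$, then
$\alpha(x)$ is the composite of $B_y\to H^1(\cC_y,\cV)$ with the Serre
pairing against $dW(x)$.
\end{enumerate}
The sign of the trace in (M2) is fixed once and for all by the following
construction, which is that of \cite[Sections 4.1--4.2]{PV}. In particular,
the fundamental factorizations of \cite{PV} come from models. We recall the
argument to show that collisions of positive markings do not affect it.

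\begin{lemma}[Existence of models]\label{existence}
Every spin datum has a model with $Z$ surjective.
\end{lemma}
\begin{proof}
Multiplication of sections gives $\Sym^{\le d}K\to R\pi_*\omega_\pi(D)$.
The residue sequence and the trace $R\pi_*\omega_\pi\to\OO_Y[-1]$ give a
null-homotopy of the sum of the residues, and hence of $W_U\circ\ev$.
Represent $K$ and $\ev$ by $\beta$ and $Z$. Adding a contractible summand
makes $Z$ surjective. The null-homotopy is a hypercohomology cochain of the
Koszul complex $(\Sym A^\vee\otimes\Lambda B^\vee,\iota_\beta)$. It is
represented by a section $\alpha$ satisfying (M1) as soon as
\[
 H^{>0}(Y,\Sym^aA^\vee\otimes\Lambda^bB^\vee)=0\qquad(b\ge1,\ a+b\le d).
\]
To arrange this, choose a surjection $B'\to B$ from a sum of copies of
$\OO_Y(-k)$, and pass to $[A\times_BB'\to B']$. The dual of $A\times_BB'$
has the left resolution $B^\vee\to A^\vee\oplus B'^\vee$. Taking its tensor
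powers, we obtain the required vanishing for large $k$ from Serre's
theorem.

Let $x$ be as in (M2) and $\xi\in H^1(\cC_y,\cV)$. The term of $W(x+\xi)$
linear in $\xi$ is $dW(x)\xi$. Since $dW(x)$ has no poles, this term lifts
to $H^1(\cC_y,\omega)$, and the null-homotopy evaluates on it as the trace.
This is (M2).
\end{proof}

Let $\MF(U,W_U)$ be the $\Z/2$-graded category of matrix factorizations,
without equivariance. Its Hochschild homology is the tensor product of the
twisted Jacobian spaces of the $W_{g_i}$, and lies in one parity
\cite{Dyc}. A model defines the functor
\[
 \Phi(\cF)=p_*\bigl(Z^*\cF\otimes(\Lambda B^\vee,\ \alpha\wedge+\iota_\beta)\bigr),
 \qquad p:\tot(A)\to Y,
\]
from $\MF(U,W_U)$ to two-periodic complexes on $Y$. The cohomology of the
complex on $\tot(A)$ is supported where $Z$, $\beta$ and $\alpha$ all
vanish. By (M2) this locus is the zero section, so $\Phi(\cF)$ is perfect.
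Identify $\HH_*(Y)$ with $H^*(Y,\C)$ by the Hochschild--Kostant--Rosenberg
map, normalized to preserve Chern characters. For $a=\bigotimes a_i$ put
\begin{equation}\label{class}
 \Lambda_Y(a)=(-1)^{\rk K}\Td(K)^{-1}\,\Phi_*(a)\in H^*(Y,\C).
\end{equation}
This class commutes with base change. It does not depend on the
trivializations, because the $a_i$ are $G$-invariant.

\begin{lemma}[Independence of the model]\label{independence}
The class \eqref{class} depends only on the spin datum.
\end{lemma}
\begin{proof}
Suppose first that a model varies algebraically with
$\lambda\in\mathbb A^1$. Connes' operator is zero on $\HH_*(\MF(U,W_U))$ by
parity. Hence $\Phi_*(a)$ is closed for the de Rham differential of
$Y\times\mathbb A^1$. The differential of $Y$ vanishes on its Hodge
cohomology, so the restriction to $Y\times\{\lambda\}$ is constant.

We use this twice. For fixed $\beta$ and $Z$, both conditions are affine in
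$\alpha$, so any two choices of $\alpha$ are joined by a line. If
$h:B\to U\otimes\OO_Y$ is a homotopy, then
\[
 Z_\lambda=Z+\lambda h\beta,\qquad
 \alpha_\lambda(x)=\alpha(x)-\int_0^\lambda h^\vee dW_U(Z_\sigma x)\,d\sigma
\]
is a family of models; condition (M2) persists because $dW_U(0)=0$.

Next pull back $Z$ and $\alpha$ along a termwise surjective
quasi-isomorphism $[A'\to B']\to[A\to B]$. We obtain a model and a natural
map $\Phi\to\Phi'$. Locally on $Y$, the functor $\Phi'$ is $\Phi$ tensored
with the Koszul resolution of $\OO_Y$ attached to the kernel. The map is
therefore a quasi-isomorphism.

Finally, any two models are dominated in this way by one complex, on which
the two maps $Z$ are homotopic. To see this, take a roof in the derived
category, truncate it to degrees $0,1$, and add contractible summands to
obtain surjectivity.
\end{proof}

\begin{lemma}[Descent to the curves]\label{descent}
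A family of marked curves over a smooth proper algebraic space $\mathcal M$
has a unique class $\Lambda(a)\in H^*(\mathcal M,\C)$ such that
$f^*\Lambda(a)=\Lambda_Y(a)$ whenever $Y$ is smooth and projective and the
family pulled back by $f:Y\to\mathcal M$ is given a spin datum.
\end{lemma}
\begin{proof}
Assume $\mathcal M$ connected. Choose an alteration $f_0:Y_0\to\mathcal M$
of degree $\delta$ with a spin datum. We must take
$\Lambda=\delta^{-1}f_{0*}\Lambda_{Y_0}$. The operator $f^*f_{0*}$ is
induced by a cycle on $Y_0\times_{\mathcal M}Y$. On an alteration of each
component of this cycle the two spin data agree, and so do the pullbacks of
$\Lambda_{Y_0}$ and $\Lambda_Y$. The projection formula gives
$f^*f_{0*}\Lambda_{Y_0}=\Lambda_Y\cdot f^*f_{0*}1=\delta\Lambda_Y$.
\end{proof}

On $\Mbar_{0,m}$, with types in $[0,1)^N$, these are the genus-zero classes
of the reduced theory of \cite[Section 5]{PV}. Passing to the reduced
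theory amounts to forgetting the equivariance of $\Phi$ and applying the
twist in \eqref{class}; see also \cite[Sections 1.2--1.3]{Pol16}.
Conventions that rescale the broad sectors do not affect what follows.

\subsection{Concavity, vanishing and rational tails}
We use the fact that the stabilized residue field $\C^\st$ has Chern
character zero in $\HH_*(\MF(V_g,W_g))$ whenever $V_g\ne0$
\cite[Section 4.3]{PVHRR}.

\begin{lemma}[Concave families]\label{concave}
Suppose that $H^0(\cC_y,\cV)=0$ for every $y$. If there is a broad marking,
then $\Lambda=0$. Otherwise $\Lambda=c_{\mathrm{top}}((R^1\pi_*\cV)^\vee)$.
\end{lemma}
\begin{proof}
Take $A=0$, $B=R^1\pi_*\cV$ and $\alpha=0$. Then
$\Phi(\cF)=\cF|_0\otimes\Lambda B^\vee$. Up to a shift, $\cF|_0$ is
$\operatorname{Hom}(\C^\st,\cF)$. On Hochschild homology this functor is
the pairing with $\ch(\C^\st)$, which is zero if $U\ne0$. If $U=0$, use
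$\Td(B)\ch(\lambda_{-1}B^\vee)=c_{\mathrm{top}}(B)$.
\end{proof}

\begin{lemma}[Ramond vanishing]\label{ramond}
Let a positive marking $p_0$ be disjoint from the others and have type
$\theta\in(0,1]^N$ with some $\theta_j=1$. Then $\Lambda=0$.
\end{lemma}
\begin{proof}
Put $g=e^{2\pi i\theta}$. Replace $L_j$ by $L_j(p_0)$ whenever
$\theta_j=1$. After a finite cover of $Y$, this gives a spin datum $\cV^0$
for which $p_0$ is broad of sector $g$. Choose a model for it with
surjective $Z$, and let $Z_0:A\to V_g\otimes\OO_Y$ be the component at
$p_0$. Then $[\ker Z_0\to B]$ represents $K$. The restrictions of $Z$ and
$\alpha$ satisfy (M1) and (M2), since the sections $x$ in (M2) are the same
for $\cV$ and $\cV^0$. The factorization $Z_0^*\C^\st$ is the Koszul
stabilization of $\tot(\ker Z_0)$. Consequently
$\Phi(\cF)\cong\Phi^0(\cF\boxtimes\C^\st)$, and
$\Phi_*(a)=\Phi^0_*(a\otimes\ch\C^\st)=0$.
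\end{proof}

By this lemma, a marking of type $\theta\in(0,1]^N$ that is disjoint from
the others always represents the insertion $e_\theta$.

\begin{proposition}[Removal of a tail]\label{tail}
Let the family be $C'\cup C''$, where $C''$ is a $\mathbb P^1$-bundle
meeting $C'$ in a section of nodes. Suppose that $C''$ carries one positive
marking of type $\theta$ and $k$ markings of type $2q$, all equal to the
same section $p_0$. Put $z=c_1(T_{p_0}C'')$. Then
\[
 \Lambda_{C'\cup C''}(a)=\Lambda_{C'}\bigl(a,c_{\theta+kq}(z)\bigr),
\]
where the last insertion is placed at the node.
\end{proposition}
\begin{proof}
Put $\eta=\theta+kq$. On the tail $\cC''$, the bundle $L_j$ has degree
$-\eta_j<0$. It has no sections, so $R=R^1\pi_*(\cV|_{\cC''})$ is a vector
bundle. By \eqref{spin}, $c_1(L_j|_{p_0})=-\eta_jz$. The twist of
$L_j|_{\cC''}$ by $(\lceil\eta_j\rceil-1)p_0$ has degree in $[-1,0)$ and
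therefore no cohomology. Hence $R$ is filtered by the line bundles
$L_j(ip_0)|_{p_0}$ with $1\le i<\eta_j$, and
\begin{equation}\label{taileuler}
 c_{\mathrm{top}}(R^\vee)=\prod_j\prod_{1\le i<\eta_j}(\eta_j-i)z .
\end{equation}

Let $\cV'$ be the kernel of $\cV\to\cV|_{\cC''}$. After forgetting the
stack structure at the node, it is a spin datum on $C'$. The node becomes
a positive marking, whose type lies in $(0,1]^N$ and is congruent to $\eta$
modulo $\Z^N$. Take a model for $\cV$. The map $B\to R^1\pi_*\cV\to R$ is
surjective. If $B'$ is its kernel, then $[A\to B']$ represents
$R\pi_*\cV'$. The map $Z$ and the restriction $\alpha|_{B'}$ satisfy (M1).
They satisfy (M2) because $\cV$ and $\cV'$ have the same sections and
$\omega_{C'}\to\omega_{C'\cup C''}$ respects traces.

Filter $\Lambda B^\vee$ by the powers of the ideal generated by $R^\vee$.
The operator $\alpha\wedge$ preserves this filtration. So does
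$\iota_\beta$, which is a derivation that kills $R^\vee$. Thus $\Phi$ has a
finite filtration with quotients $\Lambda^iR^\vee[i]\otimes\Phi'$.
Additivity gives $\Phi_*=\ch(\lambda_{-1}R^\vee)\Phi'_*$. Since
$[K]=[R\pi_*\cV']-[R]$, the twist in \eqref{class} turns this factor into
\eqref{taileuler}. Lemma~\ref{ramond} identifies the insertion at the node
with $e_\eta$.
\end{proof}

\section{Wall-crossing and the quantum connection}\label{sec:wall}
\subsection{Localization on the master space}
Let $\Mbar_{m|n}$ be Hassett's space of genus-zero curves with $m\ge2$
markings of weight one and $n$ markings of small weight $\epsilon$. We give
the light markings type $2q$ and write
\[
 \langle a_1\psi^{k_1},\ldots,a_m\psi^{k_m}\mid n\rangle
 =\int_{\Mbar_{m|n}}\Lambda(a_1,\ldots,a_m)\prod_i\psi_i^{k_i}.
\]
For $n=0$ these are the FJRW correlators.

Let $m\ge1$ and $n\ge0$, with $(m,n)\ne(1,0)$. Zhou's master space
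$\widetilde M$ parametrizes curves with markings
$x_1,\ldots,x_m,y_0,\ldots,y_n$ and a point
$v\in T_{y_0}\cup\{\infty\}$. Each $x_i$ is disjoint from the other
markings, and the following conditions hold:
\begin{itemize}
\item $\omega(\sum x_i+y_0+\epsilon\sum_{l\ge1}y_l)$ is ample;
\item if $v=0$, then $y_0$ meets no other marking;
\item if $v=\infty$, then $\omega(\sum x_i+\epsilon\sum_{l\ge0}y_l)$ is
ample.
\end{itemize}
It is smooth and proper \cite[Section 3]{Zhou}. In genus zero its objects
have no automorphisms. Let $\C^*$ scale $v$. Choose the equivariant
parameter $z$ so that $c_1(T_{y_0})=z$ wherever $v\ne0,\infty$.

If $v\ne0,\infty$ at a fixed point, then an automorphism of the marked
curve scales $T_{y_0}$. The component of $y_0$ thus has exactly two special
points. The fixed components and the Euler classes of their normal bundles
are therefore as follows.
\begin{enumerate}[label=(\alph*)]
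\item The locus $v=\infty$. It is $\Mbar_{m|n+1}$ for $m\ge2$ and is empty
for $m=1$. Its Euler class is $z+\psi_{y_0}$.
\item The locus $v=0$. It is $\Mbar_{m+1|n}$, with Euler class
$-z-\psi_{y_0}$.
\item For each set of $k\ge1$ of the points $y_1,\ldots,y_n$, the locus
where exactly these coincide with $y_0$, on a tail carrying no other
marking. It is $\Mbar_{m+1|n-k}$. Separating the points and smoothing the
node give the Euler class $z^k(-z-\psi)$. In the exceptional case $m=1$,
$k=n$, the curve is irreducible, the locus is a point, and the Euler class
is $z^n$.
\end{enumerate}

Give $y_0$ a positive type $\theta\in(0,1]^N$ and the other $y_l$ type
$2q$. Apply Lemma~\ref{descent} to the spaces
$(\widetilde M\times(\C^{s+1}\setminus0))/\C^*$ for all $s$. This defines
$\Lambda$ in the completed equivariant cohomology of $\widetilde M$. Its
integrals against equivariant classes lie in $\C[[z]]$. By
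Lemma~\ref{ramond} and Proposition~\ref{tail}, the loci (b) and (c)
contribute
\begin{equation}\label{contribution}
 \sum_k\binom nk\Bigl\langle a_1\psi^{k_1},\ldots,a_m\psi^{k_m},
 \frac{c_{\theta+kq}(z)}{z^k(-z-\psi)}\Bigm|n-k\Bigr\rangle
\end{equation}
to the integral of $\Lambda\prod_i\psi_i^{k_i}$, apart from the exceptional
point.

\subsection{The fundamental solution}
\begin{lemma}[The mirror map]\label{lct}
One has $I_q=e_J+\tau(t)/z+O(z^{-2})$, where $\tau(t)\in tH_\nar[t]$.
\end{lemma}
\begin{proof}
Consider a nonzero term of index $n$, and let $\theta\in(0,1)^N$ be the
fractional part of $(n+1)q$. Its power of $z$ is
$-n\kappa-(|\theta|-|q|)$. Every monomial of $W$ has $\theta$-weight at
least one, so the log canonical threshold of $W$ is at most $|\theta|$.
That threshold equals $|q|$, because the singularity is isolated and
$|q|<1$ \cite[8.13--8.14]{Kol}. The power of $z$ is therefore an integer
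not exceeding $-n\kappa$.
\end{proof}

\begin{theorem}[Wall-crossing with broad insertions]\label{wall}
For all $a,b\in H$,
\begin{equation}\label{lightS}
 (S(t,z)a,b)=(a,b)+\sum_{n\ge1}\frac{t^n}{n!}
 \Bigl\langle\frac a{-z-\psi},b\Bigm|n\Bigr\rangle .
\end{equation}
\end{theorem}
\begin{proof}
Take $m\ge2$ and $\theta=2q$. By Lemma~\ref{lct},
$z^{-k}c_{2q+kq}(z)=\tau^{(k+1)}(0)+O(z^{-1})$. The coefficient of $z^{-1}$
in the localization formula is zero. Comparing (a) with
\eqref{contribution} gives
\[
 \langle a_1\psi^{k_1},\ldots,a_m\psi^{k_m}\mid n+1\rangle
 =\sum_k\binom nk
 \langle a_1\psi^{k_1},\ldots,a_m\psi^{k_m},\tau^{(k+1)}(0)\mid n-k\rangle .
\]
For $\sigma\in H_\nar$, form the series
\[
 F(\sigma,t)=\sum_{(l,n)\ne(0,0)}\frac{t^n}{l!\,n!}
 \langle a\psi^i,b,\underbrace{\sigma,\ldots,\sigma}_l\mid n\rangle .
\]
The relation says that $\partial_tF$ is the derivative of $F$ with respect
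to $\sigma$ in the direction $\tau'(t)$. Hence $F(0,t)=F(\tau(t),0)$, which
is \eqref{lightS}.
\end{proof}

Assign degree $\kappa$ to $t$ and degree one to $z$, and grade $H$ by
$\mu$. We use the identities
\begin{equation}\label{Sidentities}
 z\partial_tS+XS=0,\qquad (S(t,-z)a,S(t,z)b)=(a,b),
\end{equation}
which hold in every genus-zero cohomological field theory with unit.

\begin{corollary}[Decoupling of the broad sectors]\label{decoupling}
The operator $S$ is the identity on $H_\bro$. For each coset
$\gamma\in G/\langle J\rangle$, it preserves the span $H_\gamma$ of the
$e_g$ with $g\in\gamma$ narrow. It is homogeneous of degree zero and entire
in $t$, and $X(t)$ is polynomial. The map $a\mapsto S(1,z)z^{-\mu}a$ is an
isomorphism from $H$ to the space of flat sections of \eqref{connection}.
\end{corollary}
\begin{proof}
A curve in $\Mbar_{2|n}$ is a chain. Each component has two points that are
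nodes or heavy markings, and $n'\ge1$ light markings. By \eqref{spin},
$L_j$ has degree at most $-n'q_j$ on it. Thus Lemma~\ref{concave} applies,
and $\langle a\psi^k,b\mid n\rangle$ vanishes if $a$ or $b$ is broad.

For $a=e_g$ and $b=e_h$, a nonzero correlator requires $h^{-1}=gJ^n$. The
bundle $R^1\pi_*\cV$ has rank $\mu(g)+\mu(h)+n|q|$, and
$\dim\Mbar_{2|n}=n-1$. So we also need $k+1=n\kappa-\mu(g)-\mu(h)$. This is
the homogeneity
\[
 z\partial_zS+\kappa t\partial_tS+[\mu,S]=0 .
\]
By \eqref{Sidentities}, $X$ is homogeneous of degree $1-\kappa$. It is
therefore polynomial, and $S$ is entire in $t$. The two differential
equations for $S$ imply the last assertion.
\end{proof}

The dimension axiom of the algebraic theory is not known for all $W$
\cite{Pol16}, and this argument does not use it.

\subsection{A polynomial frame}
Let $\Theta_\nar=\Theta\cap(0,1)^N$. For $\theta\in\Theta$ with positive
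entries, put $P_\theta=SI_\theta$.

\begin{proposition}[The frame $P_\theta$]\label{frame}
For $\theta\in\Theta_\nar$, the vector $P_\theta$ belongs to $H_\nar[t,z]$.
The matrix with these columns has determinant one. Moreover $P_q=e_J$.
\end{proposition}
\begin{proof}
Use the master space with $m=1$, inserting $b\in H$ at $x_1$ and giving
$y_0$ type $\theta$. At the exceptional fixed point, the bundles $L_j$ have
negative degree. Lemma~\ref{concave} and the computation \eqref{taileuler}
show that this point contributes $z^{-n}(c_{\theta+nq}(z),b)$. Add
\eqref{contribution} and apply \eqref{lightS}. The sum is the coefficient
of $t^n/n!$ in $(P_\theta,b)$. This coefficient is a Laurent polynomial in
$z$ that lies in $\C[[z]]$, so it is a polynomial.

The series $I_\theta$ is homogeneous of degree $|\theta|-N/2$, which is the
degree of $e_\theta$. Hence $P_\theta$ is polynomial in $t$ as well, and
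the determinant is homogeneous of degree zero. It is constant, and equals
one because $P_\theta(0,z)=e_\theta$. Finally $P_q=e_J+O(z^{-1})$ by
Lemma~\ref{lct}, so $P_q=e_J$.
\end{proof}

Corollary~\ref{decoupling} and Proposition~\ref{frame} prove
Theorem~\ref{main}(i).

\begin{proposition}[An upper bound for the spectrum]\label{upper}
Every nonzero eigenvalue of $E$ is one of the $u_\ell$, and has algebraic
multiplicity at most $|G|/d$.
\end{proposition}
\begin{proof}
Let $\varepsilon_j$ be the $j$th unit vector. Formula \eqref{I} gives
$z\partial_tI_\theta=I_{\theta+q}$ and
$I_{\theta+\varepsilon_j}=z\theta_jI_\theta+q_jtI_{\theta+q}$. By
\eqref{Sidentities},
\[
 P_{\theta+q}=(z\partial_t+X)P_\theta,\qquad
 P_{\theta+\varepsilon_j}=z\theta_jP_\theta+q_jtP_{\theta+q}.
\]
So $P_\theta$ is polynomial for all
$\theta\in\Theta_\nar+\Z_{\ge0}q+\Z_{\ge0}^N$. Put
$\varphi_\theta=P_\theta(1,0)$ and write $X=X(1)$. Then
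$\varphi_{\theta+q}=X\varphi_\theta$ and
$\varphi_{\theta+\varepsilon_j}=q_jX\varphi_\theta$. If
$\theta,\theta'\in\Theta_\nar$ belong to the same coset $\gamma$, we can
write $\theta+nq=\theta'+k$ with $n\ge0$ and $k\in\Z_{\ge0}^N$. This gives
\[
 X^n\varphi_\theta=\prod_j(q_jX)^{k_j}\,\varphi_{\theta'} .
\]
These vectors form a basis of $H_\gamma$. Hence the summand of $H_\gamma$
on which $X$ is invertible is a cyclic module. Taking $\theta'=\theta$,
$n=d$ and $k=w$ shows that $X^\nu=\prod q_j^{w_j}$ on this summand, that
is, $E^\nu=T^\nu$. Each $u_\ell$ thus occurs at most once in each of the
$|G|/d$ spaces $H_\gamma$. On $H_\bro$ we have $E=0$.
\end{proof}

\section{Asymptotics of the Gamma sections}\label{sec:asymptotics}
\subsection{Chern characters and pairings}
Let $\cR_\ell\subset\cD$ be generated by the $k_\rho$ with $\deg\rho=\ell$.
These objects are exceptional and mutually orthogonal. Orlov's theorem
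\cite{Orl}, extended to the group $\widetilde G$ in \cite{BFK}, gives for
every integer $\ell$ a semiorthogonal decomposition
\begin{equation}\label{orlov}
 \cD=\langle\cR_\ell,\cR_{\ell-1},\ldots,\cR_{\ell-\nu+1},D^b(\cX)\rangle ,
\end{equation}
with no morphisms from right to left. We label the sectors as in
\cite{SZ}. The formulas of \cite{PVHRR} for the Chern character and for the
canonical pairing on $\HH_*(\cD)$ then read
\begin{align}
 \ch(k_\rho)&=\sum_{g\text{ narrow}}\rho(g)^{-1}
 \prod_j\bigl(1-e^{2\pi i\theta_j(g)}\bigr)\,e_g,\label{chern}\\
 \langle a,b\rangle_\cD&=\frac1{|G|}\sum_{g\text{ narrow}}
 \frac{a_{g^{-1}}b_g}{\prod_j(1-e^{2\pi i\theta_j(g)})}
 \qquad\text{if $a$ or $b$ lies in }H_\nar .\label{mukai}
\end{align}
On Chern characters the canonical pairing is the Euler form. Euler's
reflection formula gives
\[
 \widehat\Gamma\ch(k_\rho)=\sum_{g\text{ narrow}}\rho(g)^{-1}
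 \prod_j\frac{2\pi}{\Gamma(\theta_j(g))}\,e_g .
\]
For $G=\langle J\rangle$ and $\deg\rho=\ell$, this is the conjectured
asymptotic class of \cite{SZ}.

For flat sections put $[s,s')=(s(e^{-\pi i}z),s'(z))$. By
\eqref{Sidentities},
$[\fs(a),\fs(b))=(2\pi)^{-N}|G|^{-1}(e^{\pi i\mu}\widehat\Gamma a,\widehat\Gamma b)$.
The identity
$e^{-\pi i(\theta-1/2)}\Gamma(\theta)\Gamma(1-\theta)=2\pi/(1-e^{2\pi i\theta})$
and \eqref{mukai} now give
\begin{equation}\label{isometry}
 [\fs(a),\fs(b))=\langle a,b\rangle_\cD
 \qquad\text{if $a$ or $b$ lies in }H_\nar .
\end{equation}

\subsection{Mellin--Barnes representations}
For $\theta\in\Theta_\nar$ define the entire function
\[
 f_\theta(x)=\sum_{n\ge0}\frac{(-x)^n}{n!\prod_j\Gamma(1-\theta_j-nq_j)}
 =\frac1{2\pi i}\int\frac{\Gamma(s)\,x^{-s}\,ds}{\prod_j\Gamma(1-\theta_j+q_js)} .
\]
The contour is a positively oriented loop around the nonpositive real axis.

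\begin{proposition}[Components of the Gamma sections]\label{components}
For $\theta\in\Theta_\nar$ and $g=e^{2\pi i\theta}$,
\begin{equation}\label{componentformula}
 \bigl(P_\theta(1,-z),\fs(k_\rho)\bigr)
 =\frac{(2\pi)^{N/2}}{|G|^{1/2}}\,\rho(g)\,z^{|\theta|-N/2}
 f_\theta\bigl(\rho(J)z^{-\kappa}\bigr).
\end{equation}
\end{proposition}
\begin{proof}
By \eqref{Sidentities}, the left side is
$(2\pi)^{-N/2}|G|^{-1/2}(I_\theta(1,-z),z^{-\mu}\widehat\Gamma\ch k_\rho)$.
Put $\eta=\theta+nq$, with fractional part $\{\eta\}$. If $\eta$ is narrow,
the term of index $n$ in the last pairing is
\[
 \frac{(-z)^{-n}}{n!}\,\rho(gJ^n)\,z^{|\{\eta\}|-N/2}
 \prod_j\frac{2\pi(-z)^{\lfloor\eta_j\rfloor}\Gamma(\eta_j)}
 {\Gamma(\{\eta_j\})\Gamma(1-\{\eta_j\})} .
\]
By reflection, the $j$th factor is
$2\pi z^{\lfloor\eta_j\rfloor}/\Gamma(1-\eta_j)$. The total power of $z$ is
$|\theta|-N/2-n\kappa$. If $\eta$ is broad, the term is zero, and so is
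$1/\prod\Gamma(1-\eta_j)$.
\end{proof}

Gauss' multiplication formula converts $f_\theta$ into a Meijer function:
\begin{equation}\label{meijer}
 f_\theta(x)=d^{1/2}(2\pi)^{(1-\nu-N)/2}\prod_jw_j^{\theta_j-1/2}\;
 G^{d,0}_{d-\nu,d}\Bigl(y\Bigm|\begin{matrix}\mathbf a\\ \mathbf b\end{matrix}\Bigr),
 \qquad y=(T/\nu)^\nu x^d .
\end{equation}
Here $\mathbf b$ consists of the $k/d$ with $0\le k<d$, and $\mathbf a$
consists of the $(1-\theta_j+k)/w_j$ with $0\le k<w_j$.

We need two classical facts \cite{Bar}, \cite[Sections 5.7--5.8]{Luke}.
First, as $y\to\infty$ with $|\arg y|<(\nu+\frac12)\pi$, one has
\[
 G^{d,0}_{d-\nu,d}(y)=(2\pi)^{(\nu-1)/2}\nu^{-1/2}\,y^{\vartheta}
 e^{-\nu y^{1/\nu}}\bigl(1+O(y^{-1/\nu})\bigr),
 \qquad \nu\vartheta=\frac{1-\nu}2+\sum\mathbf b-\sum\mathbf a,
\]
uniformly on closed subsectors. Second, the formal solutions of Meijer's
differential equation at infinity have no exponential factors other than
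$1$ and $e^{-\nu\zeta y^{1/\nu}}$ with $\zeta^\nu=1$. For our parameters,
$\nu\vartheta=|\theta|-N/2$.

\begin{proposition}[Vector expansions]\label{expansion}
The expansion in Theorem~\ref{main}(iii) holds. The vectors $v_\rho$ of
degree $\ell$ are orthonormal eigenvectors of $E$ with eigenvalue $u_\ell$.
\end{proposition}
\begin{proof}
We have $\rho(J)=e^{2\pi i\ell/d}$. The argument of $f_\theta$ in
\eqref{componentformula} is thus $(e^{2\pi i\ell/\nu}/z)^\kappa$, and
$y^{1/\nu}=u_\ell/(\nu z)$, with $\arg u_\ell=2\pi\ell/\nu$. Barnes'
expansion applies on a sector slightly larger than
$|\arg z-2\pi\ell/\nu|\le\pi$. The powers of $z$ cancel, and we obtain
\[
 \bigl(P_\theta(1,-z),\fs(k_\rho)\bigr)=e^{-u_\ell/z}
 \Bigl(\frac{\rho(g)}{\sqrt{\kappa|G|}}
 \prod_j\Bigl(\frac{w_ju_\ell}\nu\Bigr)^{\theta_j-1/2}+O(z)\Bigr).
\]
The section $\fs(k_\rho)$ takes values in $H_\nar$, and the matrix of the
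$P_\theta$ has a polynomial inverse. This proves the vector expansion.
Differentiating it by Cauchy's formula and substituting in
\eqref{connection} gives $Ev_\rho=u_\ell v_\rho$.

If $\rho$ and $\rho'$ both have degree $\ell$, let $z\to0$ along
$\arg z=2\pi\ell/\nu+\pi/2$ in \eqref{isometry}. The exponentials cancel,
so $(v_\rho,v_{\rho'})=\chi(k_\rho,k_{\rho'})=\delta_{\rho\rho'}$.
\end{proof}

Propositions~\ref{upper} and \ref{expansion} prove Theorem~\ref{main}(ii).

\subsection{The formal type}
\begin{proposition}[Exponential type]\label{formal}
At $z=0$, the connection \eqref{connection} is formally a direct sum, over
$u\in\Sigma$, of regular singular connections twisted by $e^{-u/z}$. The
rank of the summand for $u$ is the multiplicity of $u$ as an eigenvalue of
$E$.
\end{proposition}
\begin{proof}
On $H_\bro$ the connection is $z\partial_z+\mu$. Let $s=S(1,z)z^{-\mu}a$
with $a$ narrow. In the proof of Proposition~\ref{components}, each sector
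of $a$ selects one residue class of $n$ modulo $d$. Hence
$z^{N/2-|\theta|}(P_\theta(1,-z),s)$ is a linear combination of the
functions $f_\theta(\zeta z^{-\kappa})$ with $\zeta^d=1$. By
\eqref{meijer}, it solves Meijer's equation in $y=(T/\nu z)^\nu$. Since the
$P_\theta$ form a frame, the narrow connection embeds in a direct sum of
such equations, twisted by powers of $z$. Its exponential factors are
therefore among the $e^{-u/z}$ with $u\in\Sigma$. The formal splitting of a
connection according to the eigenvalues of its leading term gives the
ranks.
\end{proof}

We recall the sectorial theory for connections of this type
\cite[Section 8]{HS}, \cite{SS}. For admissible $\phi$, the formal
decomposition has a unique analytic lift on a sector centered at $\phi$ of
opening greater than $\pi$. Thus the space of flat sections is
$\bigoplus_u\cS_u^\phi$, and $\dim\cS_u^\phi$ is the multiplicity of $u$.
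These spaces are locally constant in admissible $\phi$. If $s=\sum s_u$,
then along any ray in the sector $|s|$ is comparable, up to powers of
$|z|$, to the largest $|e^{-u/z}|$ with $s_u\ne0$.

Write $R_\ell=\fs(\HH_*(\cR_\ell))$. Proposition~\ref{expansion} and a
dimension count give
\begin{equation}\label{radial}
 \cS^\phi_{u_\ell}=R_\ell
 \qquad\text{for admissible $\phi$ with }|\phi-2\pi\ell/\nu|<\pi/2 .
\end{equation}

\begin{proof}[Completion of the proof of Theorem~\ref{main}]
On the ray $\arg z=2\pi\ell/\nu$ we have
$\operatorname{Re}(u/z)<\operatorname{Re}(u_\ell/z)$ for every other
$u\in\Sigma$. Suppose that $e^{u_\ell/z}s$ has moderate growth there.
Decomposing $s$ at a nearby admissible phase shows that only its
$u_\ell$-component can be nonzero. By \eqref{radial}, $s\in R_\ell$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{analytic}]
For narrow $a$ and $b$, the function $(S(t,z)a,b)$ involves only narrow
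insertions. It is therefore the same in both theories \cite{CLL}, with
signs normalized by Lemma~\ref{concave}. This covers the function
$(\fs(k_\rho),e_J)$ in the weak conjecture, and also
$(S(t,z)^{-1}e_J,b)=(e_J,S(t,-z)b)$. The analytic correlators are invariant
under all diagonal symmetries of $W$ \cite[Theorem 4.1.8]{FJR}, and these
symmetries fix $H_\nar$. Under the additional hypothesis, the analytic
operator $S$ therefore preserves $H_\nar$ and agrees there with the
algebraic one.
\end{proof}

\section{Transport to a common phase and Stokes data}\label{sec:stokes}
\subsection{Rotation of the phase}
Two consequences of the growth estimates are needed. First,
\begin{equation}\label{semiorthogonal}
 [\cS_u^\phi,\cS_{u'}^\phi)=0\qquad\text{if }h_\phi(u)<h_\phi(u').
\end{equation}
Indeed, the pairing is constant, while on $\arg z=\phi+\pi/2$ it is bounded
by a power of $|z|$ times $\exp((h_\phi(u)-h_\phi(u'))/|z|)$.

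Second, let $\phi_0$ be inadmissible, and let $\phi_+$ and $\phi_-$ be
nearby admissible phases on its two sides. Then
\begin{equation}\label{jump}
 \cS_u^{\phi_\pm}\subset\bigoplus_{u'\in\Sigma\cap(u+\R_{\ge0}e^{i\phi_0})}
 \cS_{u'}^{\phi_\mp}.
\end{equation}
For a component indexed by $u'$ can occur only if
$\operatorname{Re}((u'-u)/z)\ge0$ on the whole sector
$|\arg z-\phi_0|<\pi/2$.

Now fix an admissible $\phi$ and write $h=h_\phi$. From here on, $\ell$
ranges over the $\nu$ consecutive integers with
$|2\pi\ell/\nu-\phi|<\pi$. Those with $h(u_\ell)>0$ are larger than those
with $h(u_\ell)<0$.

\begin{proposition}[Half-plane filtrations]\label{halfplane}
For $c>0$,
\[
 \bigoplus_{h(u)\ge c}\cS_u^\phi=\bigoplus_{h(u_\ell)\ge c}R_\ell,
 \qquad
 \bigoplus_{h(u)\le-c}\cS_u^\phi=\bigoplus_{h(u_\ell)\le-c}R_\ell .
\]
\end{proposition}
\begin{proof}
Keep $h$ fixed, and consider $\bigoplus_{h(u)\ge c}\cS_u^{\phi'}$ as
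$\phi'$ varies through the admissible phases in $[\phi,\phi+\pi)$. The
function $h$ increases along every ray of direction
$\phi_0\in(\phi,\phi+\pi)$. By \eqref{jump}, the sum is independent of
$\phi'$. If $h(u_\ell)\ge c$, then $2\pi\ell/\nu$ lies in this interval, so
the sum contains $R_\ell$ by \eqref{radial}. The $R_\ell$ are independent
by \eqref{orlov}, and the dimensions agree. For the second equality, use
the interval $(\phi-\pi,\phi]$.
\end{proof}

\subsection{The semiorthogonal decomposition}
\begin{proof}[Proof of Theorem~\ref{stokes}]
Let $\cD_{\ge c}$ be generated by the $\cR_\ell$ with $h(u_\ell)\ge c$, and
define $\cD_{>c}$, $\cD_{\le c}$ and $\cD_{<c}$ in the same way. These
subcategories are generated by exceptional collections, so they are
admissible. Define $\cA_u$ by the decompositions
\begin{align*}
 \cD_{\ge h(u)}&=\langle\cD_{>h(u)},\cA_u\rangle&&\text{if }h(u)>0,\\
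 \cD_{\le h(u)}&=\langle\cA_u,\cD_{<h(u)}\rangle&&\text{if }h(u)<0,\\
 \cD&=\langle\cD_{>0},\cA_0,\cD_{<0}\rangle .
\end{align*}
By \eqref{orlov}, $\cD=\langle\cD_{>0},\cD_{<0},D^b(\cX)\rangle$. Thus
$\cA_0$ is the left mutation of $D^b(\cX)$ through $\cD_{<0}$.

Suppose $h(u_\ell)>0$. The integers $\ell'$ with
$h(u_{\ell'})\ge h(u_\ell)$ form an interval, and $\ell$ is one of its
endpoints. Hence $\cA_{u_\ell}$ is either $\cR_\ell$ or its right mutation
through $\cD_{>h(u_\ell)}$. If $h(u_\ell)<0$, the same argument gives
$\cR_\ell$ or its left mutation through $\cD_{<h(u_\ell)}$. So the $\cA_u$
form a semiorthogonal decomposition of the stated kind.

It remains to compare the subspaces. If $h(u)>0$, then $\HH_*(\cA_u)$
consists of the $a\in\HH_*(\cD_{\ge h(u)})$ with
$\langle a,\HH_*(\cD_{>h(u)})\rangle_\cD=0$. This follows from
semiorthogonality and the nondegeneracy of the Euler form on an exceptional
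collection. Likewise, $\HH_*(\cA_0)$ is defined by
\[
 \langle a,\HH_*(\cD_{>0})\rangle_\cD=0,\qquad
 \langle\HH_*(\cD_{<0}),a\rangle_\cD=0,
\]
and the case $h(u)<0$ is symmetric to the first. In each of these pairings
one argument is narrow, by \eqref{chern}. Therefore \eqref{isometry}
applies. By Proposition~\ref{halfplane} and \eqref{semiorthogonal}, the
space $\cS_u^\phi$ satisfies the conditions that define
$\fs(\HH_*(\cA_u))$.

This gives $\cS_u^\phi\subset\fs(\HH_*(\cA_u))$ for every $u$. Both
families of spaces are direct sum decompositions of the space of flat
sections, so every inclusion is an equality. The Chern characters of the
mutated exceptional objects are narrow, and the last assertion of the
theorem is again \eqref{isometry}.
\end{proof}

\end{document}
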